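\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\se}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\ct}{^{c}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Ycal}{\mathcal Y}
\newcommand{\Zcal}{\mathcal Z}

\title{\scshape A tree-decomposition displaying the tangles can be found in fixed-parameter time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that any partial tree of tangles of an integer-valued symmetric submodular function can be completed canonically in fixed-parameter time. For tangles of order at most $k$ this takes time $2^{O(k^2)}n^{O(1)}$ in general and $2^{O(k)}n^{O(1)}$ for graphs. For all maximal tangles it takes time $2^{O(w)}n^{O(1)}$, where $w$ is the branch-width, and this is optimal in the oracle model.

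As a consequence, branch-width, and hence rank-width, can be computed exactly in single-exponential fixed-parameter time.
\end{abstract}

\section{Introduction}

The tangle-tree theorem of Robertson and Seymour \cite{GMX}, carried over to matroids by Geelen, Gerards and Whittle \cite{GGW}, cuts a graph along a tree so that different tangles end up in different parts. Carmesin \cite{C} proved that one cannot get stuck while building this tree:

\begin{thm}[rough version of Theorem \ref{greedy} below]\label{intro_old}
A tree-decomposition all of whose separations are cheapest separations between tangles can always be refined so that it contains a cheapest separation between any two maximal tangles.
\end{thm}

This says that the missing separations exist, but not how to find them. We prove the following strengthening for every connectivity function on $n$ elements that is given by an oracle.

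\begin{thm}[rough version of Theorem \ref{main} below]
The refinement in Theorem \ref{intro_old} can be chosen canonically and computed in time $2^{O(w)}n^{O(1)}$, where $w$ is the largest order of a tangle. If only the tangles of order at most $k$ are to be distinguished, then time $2^{O(k^2)}n^{O(1)}$ suffices however large $w$ is, and time $2^{O(k)}n^{O(1)}$ suffices for graphs.
\end{thm}

Canonical trees of tangles are known to exist \cite{CDHH,DHL,CK}. The best previous algorithm for computing one, due to Grohe and Schweitzer \cite{GS}, takes polynomial time for fixed $k$, but the degree of the polynomial grows with $k$. For graphs, Korhonen \cite{K} computes the related $k$-lean tree-decompositions, which are not canonical, in linear time with a factor $k^{O(k^2)}$.

For general connectivity functions, Korhonen and Oum \cite{KO} recently showed how to decide in time $2^{O(k^2)}n^{O(1)}$ whether the branch-width is at most $k$, that is, whether there is no tangle of order $k+1$. We list all those tangles within the same bound. We also reduce the time for their problem to $2^{O(k)}n^{O(1)}$, see Corollary \ref{bw}.

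The dependence on $w$ is optimal up to the constant in the exponent, see Proposition \ref{lower}. We do not know whether $2^{O(k^2)}$ can be replaced by $2^{O(k)}$ for general functions when $k$ is much smaller than $w$.

\section{Notation}

Let $E$ be a set with $n\geq 2$ elements and let $f\colon 2^E\to\mathbb Z$ be a \emph{connectivity function}: it is symmetric and submodular, and $f(\emptyset)=0$. We call $f(X)$ the \emph{order} of the set $X$ and of the \emph{separation} with \emph{sides} $X$ and $X\ct$. Orders are non-negative, and
\begin{align}
f(X)+f(Y)&\geq f(X\cap Y)+f(X\cup Y),\label{sub}\\
f(X)+f(Y)&\geq f(X\sm Y)+f(Y\sm X).\label{posi}
\end{align}
Examples are matroid connectivity and cut-rank. For a \emph{graph}, $E$ is its edge set and $f(X)$ counts the vertices incident with edges of both $X$ and $X\ct$.

A \emph{tangle} of order $\theta\geq1$ declares one side of every separation of order less than $\theta$ \emph{small} and the other \emph{big}, so that no three small sets cover $E$ and no singleton is big. Thus a set of order less than $\theta$ that is covered by two small sets is small. A tangle of higher order that makes the same choices is an \emph{extension}; a tangle without extensions is \emph{maximal}. A separation \emph{distinguishes} two tangles if one of its sides is small in the first and big in the second. It does so \emph{efficiently} if no separation of lower order distinguishes them.

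The \emph{corners} of two separations are the four intersections of a side of one with a side of the other. The separations are \emph{nested} if some corner is empty; otherwise they \emph{cross}. Sets of pairwise nested separations correspond to tree-decompositions \cite{GGW}, so we work with nested sets throughout.

\begin{thm}[Carmesin \cite{C}]\label{greedy}
Among the nested sets whose members each distinguish two tangles efficiently, let $N$ be inclusion-wise maximal. Then $N$ contains an efficient separation for every pair of maximal tangles.
\end{thm}

By passing to maximal extensions, the same follows for any two distinguishable tangles. Since the tree of such a nested set has at most $2n$ nodes, there are at most $2n$ tangles of each order.

A \emph{branch-decomposition} is a tree with leaf set $E$ whose other nodes have degree three. Each edge defines a separation, and the \emph{width} is the largest order of these. The least possible width is the \emph{branch-width} $w$. There is a tangle of order $\theta$ if and only if $\theta\leq w$ \cite{GMX,GGRW}.

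Our algorithms are deterministic. Evaluations of $f$ and arithmetic operations take unit time.

\begin{thm}[Oum and Seymour \cite{OS}, in the form stated in \cite{KO}]\label{approx}
If all singletons have order at most $k$, then in time $2^{O(k)}n^{O(1)}$ one can find a branch-decomposition of width at most $4k$ or certify that $w>k$.
\end{thm}

An \emph{$(X,Y)$-cut} is a set $Z$ with $X\se Z\se Y\ct$. Let $\kappa(X,Y)$ be the least order of such a cut, and $\infty$ if $X$ meets $Y$. By \eqref{sub}, the minimum $(X,Y)$-cuts are closed under unions and intersections. So there is a smallest one, $L(X,Y)$, and a largest one, $R(X,Y)$. Both can be computed in polynomial time by submodular minimisation \cite{Sch}. Note that $\kappa(X+e,Y)>\kappa(X,Y)$ whenever $e\notin R(X,Y)$.

Our main result is the following.

\begin{thm}\label{main}
Given $k$ and a nested set $N$ of separations, each distinguishing two tangles of order at most $k$ efficiently, one can compute a nested set $N'\supseteq N$ of such separations that efficiently distinguishes any two distinguishable tangles of order at most $k$. The set $N'$ is canonical: it depends only on $f$, $k$ and $N$, and its construction commutes with isomorphisms. The running time is
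\begin{enumerate}
\item[(i)] $2^{O(k^2)}n^{O(1)}$ for every connectivity function;
\item[(ii)] $2^{O(w)}n^{O(1)}$ for every connectivity function, even for $k=\infty$;
\item[(iii)] $2^{O(k)}n^{O(1)}$ for graphs.
\end{enumerate}
\end{thm}

A \emph{guide} for a tangle of order $\theta$ is a family of at most $4^\theta$ sets such that a set of order less than $\theta$ is big if and only if it includes a member of the family. Most of the work goes into the following.

\begin{thm}\label{list}
Within each of the bounds (i)--(iii), one can compute a list of guides, one for each tangle of order at most $k$.
\end{thm}

The next section deduces Theorem \ref{main} from Theorem \ref{list}, which is proved in the section after it.

\section{Proof of Theorem \ref{main}}

We break ties between efficient separations by a second submodular function. Tie-breaking goes back to \cite{GMX}, and the corner argument below is close to that of \cite{CK}.

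Let $p=|N|$, and let $s(X)$ be the number of sides of separations in $N$ that meet both $X$ and $X\ct$. With $M=n^2+2p+1$, put
\[g(X)=M^2f(X)+Ms(X)+|X|\,|X\ct|.\]
Comparing values of $g$ means comparing first $f$, then $s$, and then the last term. The function $g$ is symmetric and submodular. Because of the last term, its submodular inequality is strict for crossing separations.

Call a separation \emph{optimal} for two tangles if it minimises $g$ among the separations distinguishing them. Optimal separations are efficient. Let $N'$ consist of $N$ and all separations that are optimal for two tangles of order at most $k$. This set is canonical. It remains to show that it is nested and to compute it.

Let $X\neq\emptyset,E$. A separation in $N$ contributes $2$ to $s(X)$ if it crosses $(X,X\ct)$, it contributes $0$ if it equals $(X,X\ct)$, and otherwise it contributes $1$. So $s(X)\leq p$ if and only if $(X,X\ct)$ is nested with $N$. By Theorem \ref{greedy}, any two distinguishable tangles have an efficient separation nested with $N$. Hence all optimal separations are nested with $N$.

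Suppose that two optimal separations $(A,A\ct)$ and $(C,C\ct)$ cross, where $g(A)\leq g(C)$. The two corners included in $C$ cannot both have $g$-value less than $g(C)$. Otherwise the two tangles for which $(C,C\ct)$ is optimal orient both corners; the one in which $C$ is small makes both small, and the other makes one of them big, contradicting optimality. The analogous statement holds for $C\ct$, $A$ and $A\ct$.

So there are corners $K_1\se C$ and $K_2\se C\ct$ with $g$-value at least $g(C)$. The $g$-values of two opposite corners sum to less than $g(A)+g(C)$. Thus $K_1$ and $K_2$ are not opposite, and the corners opposite to them have $g$-value less than $g(A)$. But these last two corners make up $A$ or $A\ct$, a contradiction. Hence $N'$ is nested.

Finally, let $\Pcal$ and $\Qcal$ be tangles with guides $\Gcal$ and $\Gcal'$. The sets big in $\Pcal$ and small in $\Qcal$ are the $(Y,Y')$-cuts, with $Y\in\Gcal$ and $Y'\in\Gcal'$, whose order is less than the orders of both tangles. We minimise $g$ over the $(Y,Y')$-cuts for each such pair. The optimal $(Y,Y')$-cuts are nested, and $Y$ and $Y'$ are non-empty, so these cuts form a chain. Hence each of them is the smallest minimiser of $g$ among the $(Y+e,Y')$-cuts for some $e\in E$. So we find them all. \qed

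\section{Proof of Theorem \ref{list}}

The sets of order $0$ form a Boolean algebra, whose atoms are the sets $L(\{e\},\emptyset)$. The tangles of order $1$ correspond to the atoms with at least two elements, and one singleton from the atom forms a guide.

We proceed by induction on the order. For the rest of this section, fix a tangle $\Tcal$ of order $\theta\geq 1$ with a guide $\Gcal$. Unless another tangle is named, `small' and `big' refer to $\Tcal$. We have to find the extensions of $\Tcal$ of order $\theta+1$.

\subsection{Rank and cores}

The \emph{rank} $\rho(X)$ is the least order of a small set including $X$. If there is no such set, then $\rho(X)=\theta$ and $X$ is \emph{spanning}. We can compute $\rho(X)$ as the minimum of $\theta$ and the numbers $\kappa(X,Y)$ with $Y\in\Gcal$.

The rank is monotone and submodular, as for the tangle matroids of \cite{GGRW}. Indeed, the union and the intersection of two small sets are each small or of order at least $\theta$, so \eqref{sub} applies; if one of the two given sets is spanning, monotonicity suffices.

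Hence the \emph{closure} $\cl(X)=\{e:\rho(X+e)=\rho(X)\}$ is monotone in $X$ and has rank $\rho(X)$. If $X$ is not spanning, then $\cl(X)$ is a small set of order $\rho(X)$. Every set has a \emph{base}: a subset of size at most $\theta$ with the same closure. Clearly
\begin{equation}\label{span}
\kappa(X,Y)\geq\theta\quad\text{whenever $X$ and $Y$ are spanning.}
\end{equation}

A set is \emph{meagre} if two small sets cover it. A non-empty set of order at most $\theta$ is \emph{solid} if it is not the union of two proper subsets of order at most $\theta$. A \emph{core} is a solid spanning set whose complement is not meagre. By \eqref{span}, cores have order exactly $\theta$.

\begin{lem}\label{core}
Let $Q$ be a core.
\begin{enumerate}
\item[(a)] If $\emptyset\neq Z\cap Q\neq Q$, then $f(Z\cup Q)<f(Z)$ or $f(Z\sm Q)<f(Z)$.
\item[(b)] If $Z$ is small, then $f(Z\cup Q)\geq\theta$ and $f(Z\cap Q)\leq f(Z)$. Moreover, $Q$ is not meagre.
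\item[(c)] If $X\se Q\ct$ is not spanning, then $\cl(X)$ avoids $Q$.
\item[(d)] If $X\se Q$, then every set between $X$ and $Q$ has order at least $\rho(X)$, and $\cl(X)\cap Q$ has order exactly $\rho(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) As $Q$ is solid, $Z\cap Q$ or $Q\sm Z$ has order greater than $f(Q)$. Apply \eqref{sub} or \eqref{posi}.

(b) If $f(Z\cup Q)<\theta$, then $Z\cup Q$ is big, and the small sets $Z$ and $(Z\cup Q)\ct$ cover $Q\ct$, which is impossible. The second inequality follows by \eqref{sub}. If two small sets covered $Q$, their intersections with $Q$ would contradict solidity.

(c) The small set $Z=\cl(X)$ does not include $Q$. If it meets $Q$, then by (a) and (b) the set $Z\sm Q\supseteq X$ is small and has order less than $\rho(X)$, which is impossible.

(d) A subset of $Q$ of order less than $\theta$ is small, as its complement is spanning. This gives the first claim. The second is trivial for spanning $X$ and otherwise follows from (b).
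\end{proof}

The next lemma is a variant of the branching algorithm in \cite[Section 3]{KO}.

\begin{lem}\label{cover}
Given $S,Y_1,\dots,Y_c\se E$ with $c\leq3$, one can find sets $Z_i\se Y_i\ct$ of order at most $\theta$ that cover $S$, or decide that there are none, in time $2^{O(\theta)}n^{O(1)}$. In the same time, one can partition a non-empty set of order at most $\theta$ into two non-empty sets of order at most $\theta$, or decide that it is solid.
\end{lem}

\begin{proof}
Start with $X_1=\dots=X_c=\emptyset$. Abandon the current branch if some $\kappa(X_i,Y_i)$ exceeds $\theta$. If the sets $R(X_i,Y_i)$ cover $S$, we are done. Otherwise pick an uncovered $e\in S$ and branch on the set $X_i$ to which it is added. This increases $\kappa(X_i,Y_i)$, so the depth is $O(\theta)$. If a solution exists, then some branch keeps $X_i\se Z_i$ for all $i$, and that branch succeeds.

To test a set $S$ for solidity, try $Y_1=S\ct+a$ and $Y_2=S\ct+b$ for all $a,b\in S$. By \eqref{posi}, a solution can be turned into a partition by replacing $Z_1$ with $Z_1\sm Z_2$ or $Z_2$ with $Z_2\sm Z_1$.
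\end{proof}

The next lemma is related to the triple covers of \cite{GS2}.

\begin{lem}\label{ternary}
In time $2^{O(\theta)}n^{O(1)}$ one can compute
\begin{enumerate}
\item[(a)] a family $\Xcal$ of spanning sets such that, whenever $E$ is partitioned into at most three sets, one of them includes a member of $\Xcal$;
\item[(b)] for any non-spanning set $F$, a subset $F_0$ of size at most $27^\theta$ such that, whenever three sets cover $F_0$, their closures cover $F$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a) put $F=E$. Start with three empty sets. As long as none of them is spanning and some $e\in F$ lies outside their closures, pick $e$ and branch on the set to which it is added. Each step increases a rank, so the depth is at most $3\theta$.

In (a), each leaf has a spanning set, since three small sets do not cover $E$; we put it into $\Xcal$. In (b), the three closures cover $F$ at each leaf, and $F_0$ is the set of all picked elements. In both cases, follow the branch that assigns each picked element to one of the given sets containing it.
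\end{proof}

In particular, every set with meagre complement includes a member of $\Xcal$.

\subsection{Extending a tangle}

A \emph{core list} is a family of spanning sets such that every core includes one of them.

\begin{lem}\label{extend}
Given a core list $\Ycal$, one can compute guides for a collection of tangles of order $\theta+1$ that contains all extensions of $\Tcal$ of that order, in time $2^{O(\theta)}(n+|\Ycal|)^{O(1)}$.
\end{lem}

\begin{proof}
Add $\Xcal$ to $\Ycal$. Let $\Tcal'$ be an extension of order $\theta+1$. An inclusion-wise minimal $\Tcal'$-big set is spanning and solid, so it is a core or has meagre complement. Hence
\begin{equation}\label{refs}
\text{every $\Tcal'$-big set includes a member of $\Ycal$.}
\end{equation}
We first show how to test whether a set $Z$ of order at most $\theta$ is $\Tcal'$-small.

\paragraph{Case 1: some core $C$ is $\Tcal'$-small.}
Let $Q$ be a minimal $\Tcal'$-big subset of $C\ct$. As $C$ is not meagre, $Q$ is a core. Pick $X,Y\in\Ycal$ with $X\se Q$ and $Y\se C$. By \eqref{span}, $Q$ is a minimum $(X,Y)$-cut. So the sets $L(X+e,Y)$ with $e\in Q$, and all unions of them, are subsets of $Q$ of order $\theta$. They cover the solid set $Q$, so $Q=L(X+e,Y)$ for some $e$.

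We claim that $Z$ is $\Tcal'$-small if and only if $Q\not\se Z$ and $f(Z\cap Q)\leq\theta$. If this condition holds, then $Z\cap Q$ is $\Tcal'$-small by the minimality of $Q$, and so is $Z\se(Z\cap Q)\cup Q\ct$. So it suffices to show that $Z$ or $Z\ct$ satisfies the condition. If neither does, then both $Z\cap Q$ and $Q\sm Z$ have order greater than $\theta$. By \eqref{sub} and \eqref{posi}, the sets $(Z\cup Q)\ct$ and $Z\sm Q$ then have order less than $\theta$. They avoid $Q$, so they are small, and they cover $Q\ct$. This is impossible, as $Q$ is a core.

\paragraph{Case 2: all cores are $\Tcal'$-big.}
Sets of order at most $\theta$ with meagre complement are $\Tcal'$-big too. So a solid set is $\Tcal'$-big if and only if it is spanning. Partition $Z$ into solid sets by applying Lemma \ref{cover} repeatedly. In each step, a set is $\Tcal'$-small if and only if both of its parts are. Hence $Z$ is $\Tcal'$-small if and only if none of the final parts is spanning.

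\medskip

Thus we can write down at most $n|\Ycal|^2+1$ tests such that each extension is described by one of them. Next we turn a test into a guide.

Suppose that the test describes $\Tcal'$. Then we can compute the rank function $\rho'$ of $\Tcal'$. If $X$ is not spanning, then $\rho'(X)=\rho(X)$. If $X$ is spanning, then by \eqref{span} and \eqref{refs} we have $\rho'(X)=\theta$ precisely when, for some $Y\in\Ycal$, we have $\kappa(X,Y)=\theta$ and $L(X,Y)$ is $\Tcal'$-small. Otherwise $\rho'(X)=\theta+1$.

Start with two empty sets. As long as both have $\rho'$-rank at most $\theta$, pick an element outside their $\rho'$-closures and branch on the set to which it is added. The depth is at most $2\theta+1$. At each leaf, put a set of $\rho'$-rank $\theta+1$ into a family $\Gcal'$. Then
\begin{equation}\label{oneside}
\text{every separation has a side that includes a member of $\Gcal'$.}
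\end{equation}
No $\Tcal'$-small set includes a member of $\Gcal'$, so $\Gcal'$ is a guide for $\Tcal'$.

We run this procedure for each of our tests, and discard the test if there is no element to pick or the depth exceeds $2\theta+1$. If the procedure finishes, then \eqref{oneside} holds whether or not the test describes a tangle. Consider the sets of order at most $\theta$ that avoid some member of $\Gcal'$. Using Lemma \ref{cover} for all triples from $\Gcal'$, we check that no three of these sets cover $E$. We also check that none is the complement of a singleton. By \eqref{oneside}, if both checks succeed then these are the small sets of a tangle with guide $\Gcal'$, and we output $\Gcal'$.
\end{proof}

Two guides describe the same tangle of order $\theta+1$ if and only if $\kappa(Y,Y')>\theta$ for all members $Y$ of the first and $Y'$ of the second. So we can remove duplicates, after which at most $2n$ guides of order $\theta+1$ remain. The size of these guides does not depend on $\Ycal$. Hence it only remains to compute core lists within the three time bounds.

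\subsection{Core lists from branch-decompositions}

Together with Theorem \ref{approx}, the following gives the bound (ii).

\begin{lem}\label{list_bw}
Given a branch-decomposition of width at most $b$, a core list can be computed in time $2^{O(\theta+b)}n^{O(1)}$.
\end{lem}

\begin{proof}
We list all spanning singletons. In addition, we run the following search at each inner node of the tree, where $Z_1,Z_2,Z_3$ is the partition of $E$ at that node.

Start with $X=Y_1=Y_2=Y_3=\emptyset$. If $X$ is spanning, list it and stop. Otherwise pick an element $e$ outside $\cl(X)$ and outside the three sets $R_i=R(Y_i,Z_i\ct)$; stop if there is none. Branch by adding $e$ either to $X$ or to the set $Y_i$ with $e\in Z_i$. Each step increases $\rho(X)$ or some $\kappa(Y_i,Z_i\ct)$, and the latter is at most $f(Z_i)\leq b$. So the depth is at most $\theta+3b$.

Let $Q$ be a core. Call a set $Z$ \emph{light} if no proper subset of $Q$ of order at most $\theta$ includes $Q\sm Z$. Since $Q$ is solid, every separation has a light side. Direct each edge of the tree away from a light side, and consider a sink.

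If the sink is a leaf $e$, then $E-e$ is light. Hence $e\in Q$, and $\{e\}$ is spanning by Lemma \ref{core}(d).

Otherwise all three sets $Z_i$ at the sink are light. Follow the branch that keeps $X\se Q$ and $Y_i\se Q\ct$. Along it, each $R_i$ avoids $Q$. Indeed, otherwise $Q\sm R_i$ is a proper subset of $Q$ including $Q\sm Z_i$, and so has order greater than $\theta$. Then $f(R_i\sm Q)<f(R_i)$ by \eqref{posi}, although $R_i\sm Q$ is a $(Y_i,Z_i\ct)$-cut.

While $X$ is not spanning, $Q$ has an element outside $\cl(X)$, so there is an element to pick. Hence this branch lists a spanning subset of $Q$.
\end{proof}

\subsection{Core lists in graphs}

For the bound (iii) we use the branching that is familiar from important separators \cite{M,CLL}.

\begin{lem}\label{list_graph}
For graphs, a core list can be computed in time $2^{O(\theta)}n^{O(1)}$.
\end{lem}

\begin{proof}
For a vertex set $I$, let $E(I)$ be the set of edges with an end in $I$, and let $\Gamma(I)$ be the set of neighbours of $I$ outside $I$. The function $|\Gamma(\cdot)|$ is submodular, and $f(E(I))\leq|\Gamma(I)|$. The \emph{interior} of an edge set $Z$ consists of the vertices incident with $Z$ but not with $Z\ct$. It has at most $f(Z)$ neighbours.

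We list $\Xcal$ and all spanning singletons. In addition, we run the following search for each $Y\in\Xcal$ and each vertex $x\notin V(Y)$. Start with $I=\{x\}$ and $S=\emptyset$. Let $I^*$ be the largest minimiser of $|\Gamma(\cdot)|$ among the vertex sets that include $I$ and avoid $S\cup V(Y)$. If $|\Gamma(I^*)|\geq\theta$, stop, and list $E(I)$ if it is spanning. Otherwise pick $u\in\Gamma(I^*)\sm S$; stop if there is none. Branch by adding $u$ either to $S$ or, if $u\notin V(Y)$, to $I$.

Adding $u$ to $S$ does not change $I^*$. Adding $u$ to $I$ increases $|\Gamma(I^*)|$ and, by submodularity, enlarges $I^*$. Hence $S\se\Gamma(I^*)$ throughout, and the depth is at most $2\theta$.

Let $Q$ be a core with $|Q|\geq2$ that includes no member of $\Xcal$. Then $Q\ct$ includes some $Y\in\Xcal$. Let $K$ be the interior of $Q$. The set $Q$ is partitioned into the sets $E(K')$ for the components $K'$ of $K$, and single edges with no end in $K$. Every union of these pieces has order at most $\theta$. As $Q$ is solid, $K$ is connected and $Q=E(K)$.

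Take $x\in K$ and follow the branch that keeps $I\se K$ and $S\cap K=\emptyset$. While $|\Gamma(I^*)|<\theta$, we have $K\not\se I^*$, since otherwise the $(Q,Y)$-cut $E(I^*)$ contradicts \eqref{span}. So $K$ meets $\Gamma(I^*)$, and there is a vertex to pick. Thus the branch ends with $|\Gamma(I^*)|\geq\theta$.

If $E(I)$ were not spanning at that point, then $\cl(E(I))\cap Q$ would have order less than $\theta$ by Lemma \ref{core}(d). Its interior would lie between $I$ and $K$ and have fewer than $\theta$ neighbours, contradicting the choice of $I^*$. So the branch lists a spanning subset of $Q$.
\end{proof}

\subsection{Core lists in general}

In general we have neither a decomposition nor vertices to branch on. Instead we compare sets by how strongly they pull on a fixed element $v$. For disjoint $P,P'\se E-v$, we say that $P$ \emph{resists} $P'$ if
\[\kappa(P+v,P')\leq\kappa(P,P'+v),\]
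and that $P$ \emph{beats} $P'$ if this inequality is strict. So $P$ resists $P'$ if and only if $P'$ does not beat $P$.

\begin{lem}\label{pull}
Let $Q$ be a core containing $v$, and let $P,P'\se E-v$ be disjoint with $P'\cap Q=\emptyset$.
\begin{enumerate}
\item[(a)] If $v\in\cl(P\cap Q)$, then $P$ resists $P'$.
\item[(b)] If $P$ meets $Q$ and some $P_0\se P\sm Q$ resists $P'$, then $P$ beats $P'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z$ be a minimum $(P,P'+v)$-cut.

(a) Let $A=\cl(P\cap Q)\cap Q$. By Lemma \ref{core}(d) we have $f(Z\cap A)\geq f(A)$. So the $(P+v,P')$-cut $Z\cup A$ has order at most $f(Z)$.

(b) By Lemma \ref{core}(a), every minimum $(P_0,P')$-cut includes $Q$ or avoids $Q$. Since $P_0$ resists $P'$, one such cut $Z_0$ contains $v$, and so includes $Q$. The $(P_0,P')$-cut $Z\cap Z_0$ meets $Q$ but misses $v$, so $f(Z\cap Z_0)>f(Z_0)$. Hence the $(P+v,P')$-cut $Z\cup Z_0$ has order less than $f(Z)$.
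\end{proof}

\begin{lem}\label{blocks}
Let $m\geq1$, and let $V\se E-v$ be partitioned into at most $r$ blocks, where $r\geq2$. In time $r^{O(\theta)}n^{O(1)}$ one can select at most $6\theta^2m$ blocks whose union meets every core $Q$ with $v\in Q$, $|Q\cap V|\leq m$ and $v\in\cl(Q\cap V)$.
\end{lem}

\begin{proof}
A \emph{team} is a union of at least one and at most $\theta$ blocks. For each union $P$ of at most $\theta+1$ blocks, greedily choose a maximal family $\mathcal A(P)$ of pairwise disjoint teams that are disjoint from $P$ and that $P$ does not resist. Choose $\mathcal B(P)$ in the same way from the teams that $P$ does not beat.

If some team $P_0$ has $|\mathcal A(P_0)|\leq m$, fix one, and select the blocks in $P_0$ and in the members of $\mathcal A(P_0)$. If some union $P_1$ of at most $\theta+1$ blocks has $|\mathcal B(P_1)|\leq(\theta+1)m$, fix one, and select the blocks in $P_1$ and in the members of $\mathcal B(P_1)$. This gives at most $6\theta^2m$ blocks.

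Suppose that the selected blocks avoid a core $Q$ as in the statement. Let $S$ be a base of $Q\cap V$. It is non-empty, since $\cl(\emptyset)$ avoids $Q$ by Lemma \ref{core}(c). Let $P^*$ be the team formed by the blocks meeting $S$. By Lemma \ref{pull}(a), every member of $\mathcal A(P^*)$ meets $Q$. So $|\mathcal A(P^*)|\leq m$, and thus $P_0$ exists.

Let $P$ be the union of $P_0$ and one block meeting $Q$. If a team avoids $P$, $Q$ and the members of $\mathcal A(P_0)$, then $P_0$ resists it by maximality, and so $P$ beats it by Lemma \ref{pull}(b). Hence $|\mathcal B(P)|\leq m+\theta m$, and thus $P_1$ exists.

Every block of $P^*$ meets $Q$, so none of them is selected. By the maximality of $\mathcal B(P_1)$, the set $P_1$ beats $P^*$. But $P_1$ avoids $Q$, so $P^*$ resists $P_1$ by Lemma \ref{pull}(a). This is a contradiction.
\end{proof}

We pass from blocks to elements by Clarkson's reweighting method \cite{Cl}.

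\begin{lem}\label{hit}
Given $v$, $V\se E-v$ and $m\geq 2$, one can compute in time $(\theta m)^{O(\theta)}n^{O(1)}$ a set $J\se V+v$ of size $(\theta m)^{O(1)}\log n$ with $v\in J$ such that
\[v\notin\cl\big((Q\cap V)\sm J\big)\]
for every core $Q$ with $v\in Q$ and $|Q\cap V|\leq m$.
\end{lem}

\begin{proof}
Put $b=6\theta^2m$, $r=4bm$ and $t=\lceil 6m\ln n\rceil$. Start with $J=\{v\}$ and with weight $1$ on each element. Perform the following round $t$ times.

Let $W$ be the weight of $V\sm J$. Add to $J$ all elements of $V\sm J$ of weight greater than $W/r$; there are at most $r$ of them. Partition the new set $V\sm J$ greedily into at most $r+1$ blocks of weight at most $2W/r$. Apply Lemma \ref{blocks}, and double the weights of all elements in the selected blocks.

In the end $|J|\leq rt+1$. In each round, the weight of $V\sm J$ grows by a factor of at most $1+2b/r=1+1/(2m)$. Suppose that the conclusion fails for $Q$. Then Lemma \ref{blocks} applies to $Q$ in every round, so some element of $Q\cap V$ is doubled at least $t/m$ times. Just after its last doubling we have $2^{t/m}\leq n\exp(t/(2m))$. This contradicts the choice of $t$, since $6(\ln2-\frac12)>1$.
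\end{proof}

Lemma \ref{hit} needs $Q\cap V$ to be of bounded size, whereas cores can be huge. We overcome this by discarding irrelevant elements, and obtain the bound (i).

\begin{lem}\label{list_general}
A core list can be computed in time $2^{O(\theta^2)}n^{O(1)}$.
\end{lem}

\begin{proof}
Put $q=27^\theta+1$ and $m=\theta q$. We maintain a linearly ordered set $U\se E$ such that
\begin{equation}\label{inv}
\text{there is no core $Q$ for which $Q\cap U$ is meagre.}
\end{equation}
By Lemma \ref{core}(b) we can start with $U=E$.

For each initial segment $U_0$ of $U$ and each $v\in U_0$, apply Lemma \ref{hit} with $V=U_0-v$. Let $\Zcal$ consist of all subsets of size at most $\theta$ of the resulting sets $J$. Since $(\ln n)^\theta\leq\theta!\,n$, this family has size $2^{O(\theta^2)}n^{O(1)}$.

Suppose that for some non-spanning $X\in\Zcal$ the set $F=\cl(X)\cap U$ has at least $q$ elements. Take $F_0$ from Lemma \ref{ternary}(b), replace $U$ by its proper subset $(U\sm F)\cup F_0$, and start again.

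This preserves \eqref{inv}. Indeed, suppose that small sets $Z_1$ and $Z_2$ cover the new set $Q\cap U$. Then $Z_1$, $Z_2$ and $F_0\sm Q$ cover $F_0$, so their closures cover $F$. The third closure avoids $Q$ by Lemma \ref{core}(c). So the small sets $\cl(Z_1)$ and $\cl(Z_2)$ cover the old set $Q\cap U$, a contradiction.

After at most $n$ restarts there is no such $X$, and we output the spanning members of $\Zcal$.

Let $Q$ be a core. Let $D$ consist of the first $m$ elements of $Q\cap U$, or of all of them if there are fewer. By \eqref{inv}, $D$ is non-empty. Choose an initial segment $U_0$ with $U_0\cap Q=D$. For $v\in D$ let $J_v$ be the set computed for $U_0$ and $v$, so that $v\notin\cl(D\sm J_v)$. It suffices to find $v$ such that $D\cap J_v$ is spanning, since a base of this set is then in our output.

\paragraph{Case 1: $D=Q\cap U$.}
Take any $v\in D$. The set $D\sm J_v$ is not spanning, as its closure misses $v$. So $D\cap J_v$ is spanning by \eqref{inv}.

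\paragraph{Case 2: $|D|=m$.}
Suppose first that $|D\cap J_v|<q$ for all $v\in D$. Put $D_0=D$, and for $i=0,\dots,\theta$ pick $v_i\in D_i$ and put $D_{i+1}=D_i\sm J_{v_i}$. This is possible because $m>\theta(q-1)$. As $v_i\notin\cl(D_{i+1})$, the rank drops in each of these $\theta+1$ steps, which is absurd.

So $|D\cap J_v|\geq q$ for some $v$. A base of $D\cap J_v$ lies in $\Zcal$, and its closure contains at least $q$ elements of $U$. As we did not restart, this base is spanning.
\end{proof}

Lemmas \ref{list_general}, \ref{list_bw} and \ref{list_graph}, each combined with Lemma \ref{extend}, give the bounds (i), (ii) and (iii). For (ii), we obtain a branch-decomposition of width at most $4w$ by applying Theorem \ref{approx} with increasing parameter, and we stop at the first order for which there is no tangle. This completes the proof of Theorem \ref{list}. \qed

\section{Concluding remarks}

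The following improves the bound $2^{O(k^2)}n^{O(1)}$ of \cite{KO}. It applies in particular to rank-width, to carving-width, and to the branch-width of graphs and of matroids given by a rank oracle.

\begin{cor}\label{bw}
Given $k$, one can find a branch-decomposition of width at most $k$, or decide that there is none, in time $2^{O(k)}n^{O(1)}$.
\end{cor}

\begin{proof}
We may assume that all singletons have order at most $k$ and, by Theorem \ref{approx}, that $w\leq4k$. By Theorem \ref{list} we can decide in time $2^{O(k)}n^{O(1)}$ whether there is a tangle of order $k+1$, and so whether $w\leq k$.

Suppose that $w\leq k$ and $n\geq3$. In an optimal branch-decomposition, some two leaves have a common neighbour. So some two elements can be identified without raising the branch-width above $k$. We find such a pair by trying all pairs, and recurse. Afterwards we attach the two elements as new leaves to the leaf that represents them.
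\end{proof}

A hidden-set construction in the style of \cite{SF} shows that the bound (ii) is best possible, even for matroids.

\begin{prop}\label{lower}
Suppose that an algorithm, possibly randomised, has oracle access to the connectivity function of a matroid and finds, with probability at least $1/2$, a nested set distinguishing all maximal tangles efficiently. Then it needs $2^{\Omega(s)}$ queries on some matroid with $16s$ elements and branch-width at most $8s$.
\end{prop}

\begin{proof}
Let $|E|=16s$, and let $A\se E$ be a uniformly random set of size $8s$. Put a copy of $U_{5s,8s}$ on each of $A$ and $A\ct$, and truncate their direct sum to rank $8s$. All orders are at most $8s$, and $f(A)=2s$.

Connectivity does not increase under restriction to $A$. Hence $f(X)\geq\min\{|X\cap A|,|A\sm X|,3s\}$. So the sets $X$ with $f(X)\leq 2s$ and $|X\cap A|\leq2s$ are the small sets of a tangle of order $2s+1$. There is an analogous tangle for $A\ct$, and $(A,A\ct)$ distinguishes the two.

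Call $X$ \emph{revealing} if $|X\cap A|$ and $|X\sm A|$ differ by more than $2s$. The sides of every separation distinguishing the two tangles are revealing. On all sets that are not revealing, $f$ agrees with the connectivity function of $U_{8s,16s}$. By Hoeffding's inequality, a fixed set is revealing with probability at most $2\exp(-s/4)$.

Run the algorithm on $U_{8s,16s}$. It can succeed on our matroid only if one of its queries in this run, or a side of one of the at most $2n$ separations it outputs, is revealing. The union bound finishes the proof.
\end{proof}

\begin{rem}
The same matroids, with $k=2s+1$, show that the bound (i) cannot be improved to $2^{o(k)}n^{O(1)}$. We leave open whether it can be improved to $2^{O(k)}n^{O(1)}$. By Lemma \ref{extend}, it would suffice to compute a core list in time $2^{O(\theta)}n^{O(1)}$.
\end{rem}

\end{document}
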